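\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\divergence}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The phase portrait of a semilinear equation for the\\ fractional Laplacian on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the bounded solutions of the one-dimensional fractional Allen--Cahn and Peierls--Nabarro equations, for every order $\gamma\in(0,1)$. Each one is a constant, a layer, or a member of a one-parameter family of periodic solutions, and it is determined by its value and slope at one point. The classification extends to a class of operators that includes the conformal fractional Laplacian on the cylinder. For general nonlinearities the classical picture is false: for every $\gamma$ there is a smooth nonlinearity whose bounded solutions encode all two-sided binary sequences.
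\end{abstract}

\section{Introduction and statement of results}

We study the bounded solutions of the non-local ODE
\begin{equation}\label{eq}
(-\Delta)^\gamma u=f(u)\quad\text{in }\R,\qquad \gamma\in(0,1).
\end{equation}
When $\gamma=1$ they can be read off from the level sets of $\frac12 (u')^2+F(u)$, where $F'=f$. A bounded solution is then periodic, or monotone, or homoclinic with a single extremum, and it is determined by $(u(0),u'(0))$.

DelaTorre and Gonz\'alez \cite{DG} proposed to carry this kind of analysis over to non-local equations. Their model was the radial fractional Yamabe equation on the cylinder $\R\times\mathbb S^{n-1}$. They found a conserved Hamiltonian, and conjectured that its level sets are closed trajectories and that the linearization gives the smallest period. Periodic solutions were constructed in \cite{DPGW}. Classification results for that conformally invariant equation were obtained for $\gamma$ close to $1$ in \cite{ADORW}, for $\gamma=\frac12$ in \cite{JLX,Bogo}, and for integer orders in \cite{Konig}.

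Equation \eqref{eq} also has a Hamiltonian \cite{CSM,CS1}, but one conserved quantity says little in an infinite-dimensional phase space. Whether every bounded solution of \eqref{eq} is of one of the three classical types is asked in \cite{CCM} and \cite[Section 5]{Cabre}. As far as we know, it has been answered only for two explicitly solvable equations of order $\gamma=\frac12$: the Benjamin--Ono equation, by Amick and Toland \cite{AT}, and the Peierls--Nabarro equation, by Toland \cite{Toland}. Other results concern solutions of a prescribed shape, namely layers \cite{CSM,CS1,CS2,PSV}, ground states \cite{FL} and periodic solutions \cite{GZD,BGQ,CCM}.

This paper has two aims. The first is to prove that the whole classical picture holds, at every order, for nonlinearities of Allen--Cahn type. The second is to show that for general $f$ the answer to the question is negative.

\medskip

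We begin by describing the operators. Let $0<Y\le\infty$ and let $\omega$ be a smooth positive function on $(0,Y)$ such that
\begin{equation}\label{weight}
\omega,\ \tfrac1\omega\ \text{ are integrable at }0,\qquad
\sigma(y):=\int_0^y\frac{ds}{\omega(s)}\to\infty\quad\text{as }y\to Y.
\end{equation}
We write $\cL u=-\lim_{y\to0}\omega\,\partial_yU$, where $U$ is the bounded solution of
\begin{equation}\label{ext}
\divergence(\omega(y)\nabla U)=0\ \text{ in }\R\times(0,Y),\qquad U(\cdot,0)=u.
\end{equation}
The Fourier symbol of $\cL$ is $\psi(\xi^2)$, where $\psi$ is an increasing homeomorphism of $[0,\infty)$. Precise definitions are given in Section \ref{sec:prelim}. A multiple of $\omega=y^{1-2\gamma}$ on $(0,\infty)$ gives $\cL=(-\Delta)^\gamma$, see \cite{CaffS}. On the nonlinearity we assume
\begin{equation}\label{F}
f\in C^1([-1,1])\text{ is odd},\quad f(1)=0,\quad \frac{f(u)}u\text{ is strictly decreasing on }(0,1].
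\end{equation}

\begin{theorem}\label{th:class}
Assume \eqref{weight} and \eqref{F}. Set $T_0=2\pi/\sqrt{\lambda_0}$, where $\psi(\lambda_0)=f'(0)$. Up to translations, the solutions of $\cL u=f(u)$ in $\R$ with $|u|\le1$ are exactly the following:
\begin{enumerate}
\item the constants $0$ and $\pm1$;
\item two layers $\pm\ell$, where $\ell$ is odd and increasing and $\ell(\pm\infty)=\pm1$;
\item for each $T>T_0$, one solution $v_T$ of minimal period $T$. It is even, it decreases on $[0,T/2]$, and $v_T(x+T/2)=-v_T(x)$.
\end{enumerate}
The amplitude $T\mapsto v_T(0)$ is an increasing homeomorphism from $(T_0,\infty)$ onto $(0,1)$.
\end{theorem}

Nothing is assumed about the symmetry, the Morse index or the behavior at infinity of $u$. For the two standard models the theorem covers all bounded solutions.

\begin{corollary}\label{cor}
Let $\gamma\in(0,1)$. Every bounded solution of
$$(-\Delta)^\gamma u=u-u^3\qquad\text{or of}\qquad(-\Delta)^\gamma u=\sin u$$
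in $\R$ is a constant, a layer joining two consecutive wells, or periodic. The minimal periods that occur are exactly the numbers $T>2\pi$. Each of them belongs to a single solution, up to translations and, for the second equation, addition of multiples of $2\pi$.
\end{corollary}

For $\gamma=\frac12$ the statement about the second equation is Toland's theorem. The statement about the first one appears to be new for every $\gamma$.

It was suggested in \cite{DG} to draw the phase portrait of a non-local ODE using only the boundary values $(u,u')$. In our setting this is legitimate, because trajectories never meet.

\begin{theorem}\label{th:phase}
Let $\gamma\in(0,1)$ and let $f\in C^\infty$ satisfy \eqref{F}. Two solutions of \eqref{eq} with values in $[-1,1]$ that have the same value and the same derivative at one point are equal.
\end{theorem}

In particular, all these solutions satisfy one autonomous equation $u''=\mathcal F(u,u')$. Our last result shows that no such description is possible for general $f$.

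\begin{theorem}\label{th:chaos}
For every $\gamma\in(0,1)$ there exist $f\in C^\infty(\R)$ and two positive even solutions $Q_0,Q_1$ of \eqref{eq}, vanishing at infinity and with $\max Q_0<\max Q_1$, such that the following holds. For every large $\Lambda$ and every $\kappa\in\{0,1\}^{\Z}$ there are points $x_j$ with $\Lambda/2\le x_{j+1}-x_j\le2\Lambda$ and a positive solution $u$ of \eqref{eq} with
\begin{equation}\label{chain}
\sup_{\R}\Big|u-\sum_{j\in\Z}Q_{\kappa_j}(\cdot-x_j)\Big|\le C\Lambda^{-1-2\gamma},
\end{equation}
where $C$ is independent of $\Lambda$ and $\kappa$. If $\kappa$ is not periodic, then $u$ is not periodic, is not monotone, and has no limit at $\pm\infty$.
\end{theorem}

The focusing power $f(u)=u^p-u$ is covered by neither Theorem \ref{th:class} nor Theorem \ref{th:chaos}, and we make no claim about it.

\medskip

Let us explain the proof of Theorem \ref{th:class}. We compare an arbitrary solution $u$ with all the solutions $v$ in the expected list, through the quotient $(U-V)/\sigma$ formed from their extensions. Since we are in two dimensions, its critical points are saddles and survive perturbation. The equation forces the critical values to tend to zero at the boundary, so if there are saddles at all, there is a highest one. But a saddle can always be raised by moving $v$ within the list. Hence there are none, and the classification follows from the intermediate value theorem.

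Comparison with a tangent member of a model family goes back to Hopf; see \cite{GM} for a general form. The planar topology of the extension is also essential in \cite{AT,FL}. What we add is the maximum principle for saddle values, Proposition \ref{prop:noncross}. The proof of Theorem \ref{th:chaos} uses a Lyapunov--Schmidt reduction of the usual kind (compare \cite{DPW}). Its non-local ingredient is the coexistence of two homoclinic solutions on the same side of an equilibrium, which is impossible for $\gamma=1$.

\medskip

Section \ref{sec:prelim} contains the facts about the extension problem that we need. In Section \ref{sec:periodic} we construct and order the periodic solutions. Section \ref{sec:ODE} gives the non-crossing principle and the proofs of Theorems \ref{th:class} and \ref{th:phase} and Corollary \ref{cor}. Theorem \ref{th:chaos} is proved in Section \ref{sec:chaos}.

\section{Preliminaries}\label{sec:prelim}

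For $\lambda>0$ let $\varphi(\cdot,\lambda)$ be the bounded solution of
$$(\omega\varphi')'=\lambda\omega\varphi\ \text{ in }(0,Y),\qquad\varphi(0)=1.$$
It is positive and decreasing. We set $\psi(\lambda)=-(\omega\varphi')(0)$, which is the minimum of $\int\omega(\chi'^2+\lambda\chi^2)$ among functions with $\chi(0)=1$. This characterization and \eqref{weight} give $\psi(0+)=0$ and $\psi(\infty)=\infty$.

We use the following classical facts \cite{SSV,KM}. By Krein's theory of strings, $\psi$ is a complete Bernstein function. If $\phi\not\equiv0$ is a complete Bernstein function, then so is $\lambda/\phi(\lambda)$. If $\phi$ is a Bernstein function and $K>0$, then $e^{-\phi}$ and $1/(K+\phi)$ are Laplace transforms of positive measures on $[0,\infty)$.

Let $\pi_K$ be the measure associated with $1/(K+\psi)$. It has mass $1/K$ and no atom at $0$. Hence
\begin{equation}\label{resolvent}
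(K+\cL)^{-1}=\int_0^\infty e^{t\partial_x^2}\,\pi_K(dt)
\end{equation}
is the convolution with a positive function $G_K\in L^1(\R)$. A bounded function $u$ is a \emph{solution} of $\cL u=f(u)$ if
\begin{equation}\label{integral}
u=G_K*h(u),\qquad h(u):=f(u)+Ku.
\end{equation}
This does not depend on $K$, and it is equivalent to the equation in the sense of distributions.

\begin{lemma}\label{lem:kernels}
For $0<y<Y$, the three functions of $\lambda$
$$\varphi,\qquad-\omega\varphi'/\psi,\qquad\varphi-\sigma\omega\varphi'$$
are Laplace transforms of positive measures $p_y$, $p_y^*$, $\tilde p_y$ of mass at most one, which converge weakly to $\delta_0$ as $y\to0$. Moreover, $p_y$ and $\tilde p_y$ have mass one and differ from $\delta_0$.
\end{lemma}

\begin{proof}
The function $\psi^y=-\omega\varphi'/\varphi$ is the analogue of $\psi$ for the interval $(y,Y)$. It is thus a complete Bernstein function that vanishes at $0$. Computing logarithmic derivatives in $y$, we find that the three functions are
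$$\exp\Big(-\int_0^y\frac{\psi^s}{\omega}\,ds\Big),\quad
\exp\Big(-\int_0^y\frac{\lambda\omega}{\psi^s}\,ds\Big),\quad
\exp\Big(-\int_0^y\frac{\lambda\sigma\omega}{1+\sigma\psi^s}\,ds\Big).$$
Each integral is a nonzero Bernstein function of $\lambda$ and tends to $0$ as $y\to0$. The first and the third vanish at $\lambda=0$.
\end{proof}

The extension of a bounded continuous function $u$ is denoted by the corresponding capital letter:
\begin{equation}\label{U}
U(\cdot,y)=\int e^{t\partial_x^2}u\;p_y(dt).
\end{equation}
It solves \eqref{ext}, and we have
\begin{equation}\label{Utilde}
\tilde U:=U-\sigma\omega U_y=\int e^{t\partial_x^2}u\;\tilde p_y(dt),\qquad
-\omega U_y=\int e^{t\partial_x^2}f(u)\;p_y^*(dt),
\end{equation}
where the last identity holds when $u$ is a solution. To check these statements, use the Fourier transform after replacing $u$, or $h(u)$ in \eqref{integral}, by test functions. Then pass to the limit by bounded convergence and interior estimates.

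Throughout Sections \ref{sec:prelim}--\ref{sec:ODE} we assume \eqref{F} and fix $K$ so that $h'>0$. Let $\cB$ be the set of solutions with $|u|\le1$, with the topology of locally uniform convergence. By \eqref{integral} it is uniformly equicontinuous and compact. Convergence in $\cB$ implies convergence of the extensions in $C^1_{loc}(\R\times(0,Y))$. Lemma \ref{lem:kernels} gives
\begin{equation}\label{boundary}
U\to u\quad\text{and}\quad\omega U_y\to-f(u)\quad\text{as }y\to0,\ \text{ uniformly in }x\in\R,\ u\in\cB,
\end{equation}
and also
\begin{equation}\label{strict}
-1<\tilde U<1\quad\text{in }\R\times(0,Y),\qquad\text{for }u\in\cB\setminus\{\pm1\}.
\end{equation}

\begin{remark}
Let $n\ge2$ and let $P_\gamma$ be the conformal fractional Laplacian of $\R\times\mathbb S^{n-1}$, acting on functions of the first variable. Put $c_{n,\gamma}=P_\gamma1$. In \cite[Section 5]{DG} its extension problem is written in divergence form, using defining functions $\rho\in(0,2)$ and $\rho^*$. With $\rho=2\tan(y/2)$ that problem becomes \eqref{ext} on $(0,\pi/2)$, where $\omega$ is a multiple of
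$$(\rho^*)^{1-2\gamma}(\rho^*/\rho)^{n-1}(1-\rho^2/4)^{n-1}\asymp y^{1-2\gamma}(\tfrac\pi2-y)^{n-1}.$$
So Theorem \ref{th:class} applies to $\cL=P_\gamma-c_{n,\gamma}$. For instance, when $b>c_{n,\gamma}$ it classifies the radial solutions of the negative curvature equation with a Hardy term,
$$(-\Delta)^\gamma w+|w|^{\frac{4\gamma}{n-2\gamma}}w=b|x|^{-2\gamma}w\quad\text{in }\R^n\setminus\{0\},\qquad |w|\le C|x|^{-\frac{n-2\gamma}2}.$$
Other admissible symbols are $\sqrt{1+\xi^2}-1$, given by $\omega=e^{-2y}$ on $(0,\infty)$, and $\xi\coth\xi-1$, given by $\omega=(1-y)^2$ on $(0,1)$.
\end{remark}

\section{The periodic solutions}\label{sec:periodic}

For an open interval $I$, let $e^{t\Delta_I}$ be the Dirichlet heat semigroup and set $\cG_I=\int e^{t\Delta_I}\pi_K(dt)$. The kernel of $\cG_I$ is symmetric and positive, and it increases strictly with $I$. A function that is odd about each finite endpoint of $I$ is a solution if and only if $v=\cG_Ih(v)$ on $I$. This is a sublinear problem, to which the usual arguments apply (compare \cite{BO}). We write $I_T=(-T/4,T/4)$.

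\begin{proposition}\label{prop:arc}
For every $T>T_0$ there is a solution $v_T$ with the symmetry and monotonicity stated in Theorem \ref{th:class}, and $T\mapsto v_T(0)$ is an increasing homeomorphism onto $(0,1)$. Label the solutions $0,\pm1,\pm v_T$ as $e_s$, where $s=e_s(0)\in[-1,1]$. Then $s\mapsto e_s\in\cB$ is continuous, and
\begin{equation}\label{order}
E_s<E_{s'}\quad\text{in }I_{T_0}\times(0,Y)\qquad\text{whenever }s<s'.
\end{equation}
\end{proposition}

\begin{proof}
Let $I$ be bounded. The map $v\mapsto\cG_Ih(v)$ preserves order, and $\cG_Ih(1)\le1$. So its iterates starting from $1$ decrease to the largest fixed point $v_I$ with values in $[0,1]$. By induction, $v_I\le v_{I'}$ on $I$ when $I\subset I'$. We extend $v_I$ by odd reflections and put $v_T=v_{I_T}$. Both $h$ and the heat semigroup preserve the class of even $T$-periodic functions that are nonincreasing on $[0,T/2]$. Hence $v_T$ belongs to this class.

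The function $\phi=\cos(2\pi x/T)$ is an eigenfunction of $\cG_{I_T}$, with eigenvalue $1/(K+\psi(4\pi^2/T^2))$. If $T>T_0$, then $\epsilon\phi$ is a subsolution for small $\epsilon>0$, and so $v_T>0$ in $I_T$. If $T\le T_0$, testing with $\phi$ and using $h(v)<h'(0)v$ for $v>0$ shows that $0$ is the only nonnegative fixed point.

Let $w\not\equiv0$ be a fixed point with $0\le w\le1$. Then $0<w\le v_T$ in $I_T$, and the symmetry of $\cG_{I_T}$ gives
$$\int_{I_T}w\,v_T\Big(\frac{h(w)}{w}-\frac{h(v_T)}{v_T}\Big)\,dx=0.$$
Thus $w=v_T$. Together with the compactness of $\cB$ and the monotonicity in $T$, this shows that $v_T$ is continuous in $T>T_0$ and tends to $0$ as $T\downarrow T_0$. As $T\to\infty$, $v_T$ converges to $\sup_I(v_I\mathbf 1_I)$. This is a positive, translation invariant solution, so it equals $1$.

Finally, on $I_T$ we have $V_T(\cdot,y)=\int e^{t\Delta_{I_T}}v_T\,p_y(dt)$. The strict monotonicity of the heat kernel in the domain gives
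$$0<v_T<v_{T'}<1,\qquad 0<V_T<V_{T'}<1\qquad\text{for }x\in I_T,\quad T_0<T<T'.$$
The remaining statements follow.
\end{proof}

Let $\cM\subset\cB$ consist of all translates of the functions $e_s$ and of all monotone elements of $\cB$. It is invariant under translations and under $v\mapsto-v$.

\begin{lemma}\label{lem:M}
The set $\cM$ is compact. If $v\in\cM\setminus\{-1\}$ and $z_0\in\R\times(0,Y)$, then there are $v_j\in\cM$ such that $v_j\to v$ and $V_j<V$ in a neighborhood of $z_0$ that does not depend on $j$.
\end{lemma}

\begin{proof}
For compactness we only need to consider a convergent sequence of translates of $v_{T_j}$ with $T_j\to\infty$. If an extremum point stays bounded along a subsequence, the limit is $\pm1$. Otherwise the limit is monotone.

Let $z_0=(x_0,y_0)$. If $V_x(z_0)\ne0$, we take small translates of $v$. Suppose that $V_x(z_0)=0$. The function $V_x$ solves the equation in \eqref{ext}, so the strong maximum principle applies to it. It follows that $V_x$ has no zeros if $v$ is monotone and not constant, and that $\partial_xV_T$ vanishes only for $x\in\frac T2\Z$. Therefore $v=e_s(\cdot-x_0)$ for some $s>-1$. By \eqref{order} we may take $v_j=e_{s_j}(\cdot-x_0)$ with $s_j\uparrow s$.
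\end{proof}

\section{ODE-type analysis}\label{sec:ODE}

For $u\in\cB$ and $z\in\R\times(0,Y)$ we define
$$\Phi_z(u)=\big(\tilde U(z),\,U_x(z)\big)\in\R^2.$$
This pair will play the role of position and velocity.

\subsection{A non-crossing principle}

\begin{proposition}\label{prop:noncross}
Let $u\in\cB$ and $v\in\cM$. If $\Phi_z(u)=\Phi_z(v)$ at one point $z$, then $u=v$.
\end{proposition}

\begin{proof}
Set $D=U-V$ and $W=W_{u,v}=D/\sigma$. Since $\sigma(y)$ solves the equation in \eqref{ext}, we have
\begin{equation}\label{W}
\divergence(\omega\sigma^2\nabla W)=0,\qquad
\nabla W=\Big(\frac{D_x}{\sigma},\,-\frac{\tilde D}{\omega\sigma^2}\Big).
\end{equation}
So $\Phi_z(u)=\Phi_z(v)$ means that $z$ is a critical point of $W$. Let $\mathcal S\subset\R$ be the set of critical values of all the functions $W_{u,v}$ with $u\in\cB$, $v\in\cM$ and $u\ne v$. Note that $\mathcal S=-\mathcal S$. We must show that $\mathcal S$ is empty.

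\emph{Step 1: $\mathcal S$ has no largest element.} Let $z_0$ be a critical point of $W=W_{u,v}$, where $u\ne v$, and let $c=W(z_0)$. By \eqref{strict} we have $v\ne-1$. The function $W$ is not constant, because $W\not\equiv0$ and $|W|\le2/\sigma\to0$ as $y\to Y$. By unique continuation, $W-c$ vanishes at $z_0$ to a finite order $k\ge2$. By \eqref{W}, its leading Taylor term is a harmonic polynomial. Hence $z_0$ is an isolated zero of $\nabla W$, of index $1-k\ne0$, and
\begin{equation}\label{loj}
|W(z)-c|\le C|z-z_0|\,|\nabla W(z)|\quad\text{near }z_0.
\end{equation}

Take $v_j$ from Lemma \ref{lem:M}, and write $W_{u,v_j}=W+Z_j$ with $Z_j=(V-V_j)/\sigma$. We have $Z_j\to0$ in $C^1_{loc}$. Since the index is not zero, $W+Z_j$ has critical points $z_j\to z_0$. The $Z_j$ are positive solutions of the equation in \eqref{W} in a fixed neighborhood of $z_0$. Harnack's inequality and the gradient estimate therefore give
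$$|\nabla W(z_j)|=|\nabla Z_j(z_j)|\le CZ_j(z_j).$$
Using \eqref{loj} we obtain, for large $j$,
$$W_{u,v_j}(z_j)\ge c+\big(1-C|z_j-z_0|\big)Z_j(z_j)>c.$$
Also $v_j\ne u$ for large $j$, so this value belongs to $\mathcal S$.

\emph{Step 2: critical values are small near both ends of $(0,Y)$.} At a critical point $(x,y)$ with value $c$ we have $\tilde D=0$, and thus
\begin{equation}\label{c}
c=\frac{D(x,y)}{\sigma(y)}=\omega(y)D_y(x,y).
\end{equation}
The first expression shows that $c\to0$ as $y\to Y$. The second one and \eqref{Utilde} show that $|c|\le2\max|f|$. Consequently $D(x,y)=c\,\sigma(y)\to0$ as $y\to0$. By \eqref{boundary} it follows that $u(x)-v(x)\to0$, and then that
$$c=f(v(x))-f(u(x))+o(1)\to0\quad\text{as }y\to0.$$
Both limits are uniform in $u$, $v$ and $x$.

\emph{Step 3.} Suppose that $\mathcal S\ne\emptyset$. By symmetry and Steps 1 and 2, the number $c^*=\sup\mathcal S$ is positive and finite. Choose pairs $(u_j,v_j)$ and critical points $(x_j,y_j)$ whose values tend to $c^*$. After a translation, $x_j=0$. By Step 2 the $y_j$ stay in a compact subset of $(0,Y)$. Since $\cB$ and $\cM$ are compact, a subsequence converges to a pair $(u,v)$ and a critical point with value $c^*$. As $c^*\ne0$, we have $u\ne v$. Thus $c^*\in\mathcal S$, which contradicts Step 1.
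\end{proof}

\subsection{The classification}

We now prove Theorem \ref{th:class}. Let $u\in\cB$ be not monotone. Then $U_x$ changes sign, so it vanishes at some point $z_0=(x_0,y_0)$. The continuous function $s\mapsto\tilde E_s(0,y_0)$ equals $\pm1$ at $s=\pm1$, so it takes the value $\tilde U(z_0)$ for some $s$. Since $e_s$ is even, $\Phi_{z_0}(u)=\Phi_{z_0}(e_s(\cdot-x_0))$. Proposition \ref{prop:noncross} gives $u=e_s(\cdot-x_0)$. We have shown that
$$\cB=\cM.$$

It remains to describe the monotone solutions. Their limits at $\pm\infty$ are zeros of $f$. As $T\to\infty$, the solutions $v_{(0,T/2)}$ converge to an odd, nondecreasing and nonzero solution $\ell$, and thus $\ell(\pm\infty)=\pm1$.

Let $u\in\cB$ be any nondecreasing and nonconstant solution, and fix $y$. The curve $x\mapsto\Phi_{(x,y)}(u)$ goes from $(u(-\infty),0)$ to $(u(+\infty),0)$. The corresponding curve of $v_T$ is closed. It consists of two graphs, one on each side of the horizontal axis, joining the points $(\pm\tilde V_T(0,y),0)$, and $0<\tilde V_T(0,y)<1$. So it separates the origin from $(\pm1,0)$. The two curves are disjoint by Proposition \ref{prop:noncross}, and hence $u(\pm\infty)=\pm1$. Translate $u$ so that $\tilde U(0,y)=0$. Then $\Phi_{(0,y)}$ takes the same value at $u(x)$ and at $-u(-x)$, so $u$ is odd.

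Fix $\tau>0$, and let $\ell_\tau=\ell(\cdot+\tau)$ and $M=\sup_{x\ge0}u/\ell_\tau$. If $M>1$, the supremum is attained at some $x_0>0$. By \eqref{F}, on $(0,\infty)$ we have $h(u)\le h(\min\{1,M\ell_\tau\})<Mh(\ell_\tau)$. Therefore
$$u=\cG_{(0,\infty)}h(u)<M\,\cG_{(-\tau,\infty)}h(\ell_\tau)=M\ell_\tau\quad\text{at }x_0,$$
which is impossible. Letting $\tau\to0$ we get $u\le\ell$ on $(0,\infty)$. Exchanging the roles of $u$ and $\ell$, we conclude that $u=\ell$. The monotonicity of $\ell$ and $v_T$ is strict by \eqref{resolvent} and \eqref{integral}. This completes the proof of Theorem \ref{th:class}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $u$ solve the first equation, and take $K$ so large that $h$ is increasing on the range of $u$. Then \eqref{integral} gives $f(\sup u)\ge0\ge f(\inf u)$. Hence $|u|\le1$ and Theorem \ref{th:class} applies.

For the second equation we divide $u$ by $\pi$, so that $f$ satisfies \eqref{F} and is $2$-periodic. Fix an odd integer $N>\sup|u|$ and let $\cB$ be the set of solutions bounded by $N$. Extend the arc $e_s$ to $|s|\le N$ by $e_{s+2}=e_s+2$. It is still continuous and satisfies \eqref{order}. So the proof of $\cB=\cM$ is unchanged, with $\pm N$ in place of $\pm1$. If $u$ is increasing with limits $a<b$, then $F<F(a)=F(b)$ on $(a,b)$, by \cite[Theorem 2.2]{CS1}. Thus $a$ and $b$ are consecutive odd integers, and Theorem \ref{th:class} applies again.
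\end{proof}

\begin{remark}
The Hamiltonian of \cite{CS1,DG} is $F(u)+\frac12\int_0^Y\omega\,(U_x^2-U_y^2)\,dy$. At a zero of $v_T$ it reduces to $F(0)+\frac12\int\omega\,(\partial_xV_T)^2\,dy$. Comparing the solutions $v_{(0,T/2)}$ along $x=0$ and using Hopf's lemma, we see that it is strictly increasing in $T$. Each of its levels thus contains at most one closed trajectory.
\end{remark}

\subsection{The boundary phase portrait}

Here we prove Theorem \ref{th:phase}. Now $\omega$ is a multiple of $y^{1-2\gamma}$, and the elements of $\cB$ are smooth with bounded derivatives. Let $u,v\in\cB$ and suppose that $d=u-v$ satisfies $d(0)=d'(0)=0$. Differentiating \eqref{integral}, we see that $\ell'>0$ and that $v_T'$ vanishes only on $\frac T2\Z$. So if $u'(0)=0$, both $u$ and $v$ equal $e_{u(0)}$.

Assume then that $v'(0)\ne0$ and, for contradiction, that $d\not\equiv0$. By \eqref{Utilde}, $\tilde V_x$ is continuous up to $y=0$ and nonzero near the origin. On a small half-disc we can therefore solve $\tilde V(x+\tau,y)=\tilde U(x,y)$ for a continuous function $\tau(x,y)$, with $|\tau|\le C|\tilde D|$. No small translate of $v$ equals $u$. By Proposition \ref{prop:noncross}, $U_x(x,y)-V_x(x+\tau,y)$ has no zero in the open half-disc. So, for one choice of sign,
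\begin{equation}\label{onesided}
\pm D_x\ge-C|\tilde D|\quad\text{near the origin.}
\end{equation}
Note also that $\cL d=qd$ for a smooth function $q$.

Suppose first that $d$ vanishes at $0$ to a finite order $k\ge2$. Integrating \eqref{ext} twice in $y$ and iterating, we get for every $N$
$$D(x,y)=\sum_{j<N}\Big(a_jy^{2j}d^{(2j)}(x)+b_jy^{2j+2\gamma}(\cL d)^{(2j)}(x)\Big)+O(y^{2N}),\qquad a_0=1.$$
Hence, as $r\to0$, the functions $r^{-k}D(r\,\cdot)$ converge to a homogeneous polynomial solution $\Pi$ of degree $k$, which is even in $y$ and has $\Pi(1,0)\ne0$. The convergence is in $C^1_{loc}(\{y>0\})$, so \eqref{onesided} gives $\pm\Pi_x\ge0$. But $\Pi_x$ is a nonzero homogeneous solution of degree $k-1\geq1$ that is even in $y$. By the divergence theorem, $y^{1-2\gamma}\Pi_x$ has integral zero over the upper unit half-circle. This is a contradiction.

Suppose now that $d$ vanishes to infinite order at $0$. Then so does $\cL d$. The singular integral formula for $\cL(d^{(j)})(0)$ and integration by parts give
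\begin{equation}\label{moments}
\int_{\R}d(x)\,x^{-j}\,|x|^{-1-2\gamma}\,dx=0,\qquad j=0,1,2,\dots
\end{equation}
Letting $y\to0$ in \eqref{onesided} we have $\pm d'\ge-C|d|$, and so $\pm x\,d(x)\ge0$ on some interval $(-\epsilon,\epsilon)$. The region $|x|\ge\epsilon$ contributes $O(\epsilon^{-j})$ to \eqref{moments}. Letting $j\to\infty$ through odd values, we conclude that $d=0$ on $(-\epsilon,\epsilon)$. Then \eqref{moments} and the Weierstrass theorem in the variable $1/x$ give $d\equiv0$. This contradiction proves Theorem \ref{th:phase}.

\section{Non-periodic solutions}\label{sec:chaos}

In this section $\cL=(-\Delta)^\gamma$ and $f(u)=g(u)-u$, where $g$ is smooth and vanishes on $(-\infty,\theta]$ for some $\theta>0$. Equation \eqref{eq} reads $u=G*g(u)$, with $G=G_1$. Rotating the contour in the Fourier integral gives
$$G(x)=\frac{\sin\pi\gamma}{\pi}\int_0^\infty\frac{s^{2\gamma}e^{-s|x|}}{1+2s^{2\gamma}\cos\pi\gamma+s^{4\gamma}}\,ds.$$
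Thus $G$ is smooth away from $0$ and strictly decreasing in $|x|$, and $G(0+)<\infty$ exactly when $\gamma>\frac12$. Moreover, as $x\to+\infty$,
\begin{equation}\label{tail}
G(x)=O(x^{-1-2\gamma}),\qquad G'(x)\sim-c_\gamma x^{-\beta},\qquad\beta=2+2\gamma,\quad c_\gamma>0.
\end{equation}

A \emph{pulse} is a positive even solution $Q$ that vanishes at infinity and satisfies $g'(Q)\ge0$. Its \emph{mass} is $\int g(Q)=\int Q>0$. Since convolution with $G$ gains $2\gamma$ derivatives, pulses are smooth. We call $Q$ \emph{non-degenerate} if the kernel of $\phi\mapsto\phi-G*(g'(Q)\phi)$ in $C_0(\R)$ is spanned by $Q'$.

\subsection{Two homoclinic solutions}

\begin{proposition}\label{prop:two}
For every $\eta>0$ there is a nonlinearity $g$ with two non-degenerate pulses $Q_0,Q_1$ such that $\max Q_0<\max Q_1$ and whose masses satisfy $|m_1/m_0-1|<\eta$.
\end{proposition}

\begin{proof}
We prescribe the right-hand side and recover $g$ from it. Let $\mathcal C$ be the convex cone of nonzero even functions $\mu\in C_c^\infty(\R)$ with $\mu'\le0$ on $(0,\infty)$. For $\mu\in\mathcal C$, the function $Q=G*\mu$ satisfies
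\begin{equation}\label{Qprime}
Q'(x)=\int_0^\infty\big(G(x-z)-G(x+z)\big)\mu'(z)\,dz<0\quad\text{for }x>0,
\end{equation}
and $Q''(0)=-2\int_0^\infty G'\mu'<0$. Both $Q$ and $\mu$ are smooth functions of $x^2$. Hence $\mu=g_\mu(Q)$ for a smooth function $g_\mu$ of the required form, and $Q$ is a pulse for $g_\mu$. The potential in the linearized equation is $q_\mu=\mu'/Q'\ge0$. On odd functions the linearized integral operator has a positive kernel and, by \eqref{Qprime}, the positive eigenfunction $-Q'$. By the Perron--Frobenius theorem, the odd part of the kernel is spanned by $Q'$. So non-degeneracy only has to be checked on even functions.

\emph{Step 1: a wide pulse.} Let $\zeta$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $\zeta'<0$ in between. Put $\mu_A(x)=\zeta(|x|-r)$, $A=G*\mu_A$ and $q=q_{\mu_A}$. The even and odd parts of $q^{1/2}Gq^{1/2}$ are the operators $S_r^\pm$ on $L^2(0,1)$ with kernels
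$$q(r+x)^{1/2}\,\big(G(x-z)\pm G(x+z+2r)\big)\,q(r+z)^{1/2}.$$
As $r\to\infty$, $q(r+\cdot)$ converges uniformly to $\zeta'/(G*\zeta')$. So $S_r^+$ converges in norm to a compact, positivity improving operator, which has a positive eigenfunction with eigenvalue $1$. Therefore the second eigenvalue of $S_r^+$ is less than $1$ for large $r$. Its first eigenvalue is larger than that of $S_r^-$, which equals $1$.

We fix such an $r$. Then $A$ is non-degenerate. By the Birman--Schwinger principle, the form
$$\mathcal Q(\phi)=\int\big(|(-\Delta)^{\gamma/2}\phi|^2+(1-q)\phi^2\big)\,dx$$
is non-degenerate and has Morse index one on the even functions of $H^\gamma(\R)$. We write $g_A=g_{\mu_A}$, extended so that $g_A=1$ on $[A(r),\infty)$.

\emph{Step 2: a taller pulse.} Let $J=\{r/2\le|x|\le r+2\}$. For an even function $b$ close to $A$ in $C^1(J)$, let $\mu[b]$ be equal to $1$ for $|x|<r/2$, to $g_A(b)$ on $J$, and to $0$ elsewhere. This function is $C^1$ and nonincreasing in $|x|$. Let $\nu$ be an even probability measure supported in $[-r/4,r/4]$. By Step 1 and the implicit function theorem, for small $m>0$ the equation
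$$b=G*\mu[b]+m\,G*\nu\quad\text{on }J$$
has a unique even solution near $A$. It is a $C^1$ function of the forcing term $m\,G*\nu\in C^1(J)$. Let $B_\nu=G*(\mu[b]+m\nu)$.

We claim that $B_{\delta_0}(0)>A(0)$ for small $m$. If $\gamma\le\frac12$, the left-hand side is infinite. If $\gamma>\frac12$, it equals $A(0)+m\,w(0)+o(m)$, where $w\in H^\gamma$ is the even solution of $(\cL+1-q)w=\delta_0$. Because $\gamma<1$ and $A'$ changes sign, taking the absolute value strictly lowers its Gagliardo seminorm. Hence
$$\mathcal Q(|A'|)<\mathcal Q(A')=0,\qquad\text{while}\qquad\mathcal Q(w,|A'|)=|A'(0)|=0.$$
A non-degenerate form of index one is positive definite on the orthogonal complement of a negative vector. Thus $w(0)=\mathcal Q(w)>0$, and the claim follows.

Fix a small $m$, and take $\nu\in\mathcal C$ with unit mass and support in $[-\rho,\rho]$. We have $B_\nu(\rho)\ge(G*\mu[b])(\rho)+mG(2\rho)$, and the right-hand side tends to $B_{\delta_0}(0)$ as $\rho\to0$. So $B=B_\nu$ satisfies $B(\rho)>A(0)$ for small $\rho$. Since $B$ is decreasing in $|x|$, we have $\mu[b]=g_A(B)$ on all of $\R$. By bootstrap $B$ is smooth, and $\mu_B=g_A(B)+m\nu$ belongs to $\mathcal C$. Now $g_{\mu_B}=g_A$ on $(-\infty,B(\rho)]$, which contains the range of $A$. Therefore $A$ and $B$ are both pulses for $g_{\mu_B}$. Their masses differ by $O(m)$.

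\emph{Step 3: non-degeneracy.} Let $\mu_t=(1-t)\mu_B+t\mu_A\in\mathcal C$. The potentials
$$q_{\mu_t}=\frac{\mu_t'(x)/x}{\big((1-t)B'(x)+tA'(x)\big)/x}$$
are supported in a fixed interval and depend analytically on $t\in[0,1]$ in the uniform norm. The pulse at $t=1$ is non-degenerate. By the analytic Fredholm theorem, $Q_1=G*\mu_t$ is non-degenerate for all small $t>0$.

Fix $\theta'\in(A(0),B(\rho))$. As $t\to0$, we have $g_{\mu_t}\to g_A$ in $C^2((-\infty,\theta'])$. By the implicit function theorem for even functions in $C_0(\R)$, $g_{\mu_t}$ has a pulse $Q_0$ that converges to $A$. It is non-degenerate, since the dimension of the kernel is upper semicontinuous. We take $g=g_{\mu_t}$, choosing first $m$ and then $t$ small enough.
\end{proof}

\subsection{Chains of pulses}

We now prove Theorem \ref{th:chaos}. Let $\delta\in(0,\frac12)$ be a small number, depending only on $\gamma$, to be fixed below. Take $g,Q_0,Q_1$ from Proposition \ref{prop:two} with $\eta=\delta^2$. Choose $R$ so that $Q_0,Q_1<\theta/2$ for $|x|\ge R-1$, and let $I=[-R,R]$. For $\varepsilon\in[-\delta,\delta]^{\Z}$ we set $x_0=0$ and $x_{j+1}-x_j=\Lambda(1+\varepsilon_j)$.

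We look for $u_j\in C(I)$ and $\alpha_j\in\R$ such that, with $\mu_j=g(u_j)\mathbf 1_I$,
\begin{equation}\label{system}
\left\{\begin{aligned}
&u_j(x)=\sum_{k\in\Z}(G*\mu_k)(x+x_j-x_k)+\alpha_jx\quad\text{on }I,\\
&\int_I(u_j-Q_{\kappa_j})\,\big(g(Q_{\kappa_j})\big)'\,dx=0.
\end{aligned}\right.
\end{equation}
For $Q=Q_0,Q_1$, the operator $\phi\mapsto\phi-G*(g'(Q)\phi)$ on $C(I)$ has kernel $\R Q'$, and its range is the annihilator of $(g(Q))'$. We also have $\int x\,(g(Q))'\ne0$ and $\int Q'\,(g(Q))'\ne0$. So, if the terms with $k\ne j$ are dropped, \eqref{system} has the solution $(Q_{\kappa_j},0)$ and its linearization there is invertible. By \eqref{tail}, the dropped terms have size and Lipschitz constant $O(\Lambda^{-1-2\gamma})$ in $\ell^\infty(\Z;C(I))$. For large $\Lambda$, the contraction principle gives a solution with
\begin{equation}\label{close}
\sup_j\|u_j-Q_{\kappa_j}\|_{C(I)}\le C\Lambda^{-1-2\gamma},
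\end{equation}
uniformly in $\kappa$ and $\varepsilon$. Each $u_j$ is continuous in $\varepsilon$ for the product topology, because this holds for the Picard iterates and they converge uniformly.

It remains to choose $\varepsilon$ so that all the $\alpha_j$ vanish. The function $\mu_j$ is zero near $\partial I$, so $u_j$ is smooth by bootstrap. Differentiate the first equation in \eqref{system}, multiply by $\mu_j$ and integrate. Since $\int g(u_j)u_j'=0$ and $\int\mu_j\,(G*\mu_j)'=0$, we get
$$\alpha_j\int\mu_j=-\sum_{k\ne j}F_{jk},\qquad
F_{jk}=\iint G'(x-z+x_j-x_k)\,\mu_j(x)\mu_k(z)\,dx\,dz=-F_{kj}.$$
Define the total force across the $j$-th gap by
$$\mathcal H_j=\sum_{i\le j<k}F_{ik}.$$
The series converges absolutely and uniformly, since $\beta>2$. We have $\mathcal H_j-\mathcal H_{j-1}=\sum_{k\ne j}F_{jk}$, and $\int\mu_j\neq0$. So it is enough to make $\mathcal H_j$ independent of $j$.

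By \eqref{tail} and \eqref{close}, for $i<k$ we have $F_{ik}=c_\gamma m_{\kappa_i}m_{\kappa_k}(x_k-x_i)^{-\beta}(1+o(1))$, uniformly as $\Lambda\to\infty$. Grouping the terms with $k-i=N$ and expanding in $\varepsilon$, we find
\begin{equation}\label{reduced}
\mathcal R_j(\varepsilon):=\frac{\Lambda^\beta\,\mathcal H_j}{c_\gamma m_0^2}-\sum_{N\ge1}N^{1-\beta}
=-(a*\varepsilon)_j+O(\delta^2)+o(1),
\end{equation}
where the constant in $O(\delta^2)$ depends only on $\gamma$, and
$$a_l=\beta\sum_{N\ge1}N^{-\beta-1}(N-|l|)_+.$$
The sequence $a$ belongs to $\ell^1(\Z)$. Its Fourier series is a positive combination of Fej\'er kernels, and the term $N=1$ shows that it is at least $\beta$. By Wiener's lemma, $a$ has a convolution inverse $a^{-1}\in\ell^1(\Z)$.

If $\delta$ is small in terms of $\gamma$, and then $\Lambda$ is large, \eqref{reduced} shows that the map $\varepsilon\mapsto\varepsilon+a^{-1}*\mathcal R(\varepsilon)$ sends $[-\delta,\delta]^{\Z}$ into itself. It is continuous for the product topology, so it has a fixed point by the Schauder--Tychonoff theorem. At the fixed point $\mathcal R=0$, and hence all the $\alpha_j$ vanish.

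Set $u=\sum_k(G*\mu_k)(\cdot-x_k)$. It equals $u_j(\cdot-x_j)$ on $x_j+I$, and it is less than $\theta$ outside these intervals. Hence $u=G*g(u)$. By \eqref{close} and the bound $G*\mathbf 1_I\le CQ_i$, we have $|G*\mu_k-Q_{\kappa_k}|\le C\Lambda^{-1-2\gamma}Q_{\kappa_k}$. So $u$ is positive and satisfies \eqref{chain}. In particular, $u$ is not monotone and has no limit at $\pm\infty$.

Finally, the set $\{u>\theta\}$ consists of widely separated clusters, one in each $x_j+I$, and the maximum of $u$ on the $j$-th cluster determines $\kappa_j$. A period of $u$ would shift these clusters by a fixed number of places, and $\kappa$ would then be periodic. This completes the proof of Theorem \ref{th:chaos}.

\end{document}
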